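# Non-Hamiltonian circle actions with $n+1$ fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract**

A Hamiltonian circle action on a closed symplectic $2n$-manifold has at least $n+1$ fixed points. We show that for every odd $n\ge5$ this minimum is also attained by symplectic circle actions that have no momentum map. Hence the lower bound of Pelayo and Tolman is sharp among non-Hamiltonian actions in all these dimensions. The main step is an embedding theorem: every sphere of dimension at least five with a fixed point free linear circle action is an invariant Lagrangian submanifold of a closed symplectic manifold on which the circle acts without fixed points.

# 1 Introduction

Consider a circle acting canonically on a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$. By the Symplectic Slice Theorem of Ortega and Ratiu [OR02], the action is *tubewise Hamiltonian*: each orbit has an invariant neighborhood with a momentum map. It is an old problem to decide when the tubes around the fixed points force a global momentum map to exist. One fixed point suffices if $M$ is Kähler (Frankel [Fr59]) or if $n\le2$ (McDuff [McD88]). A finite nonempty fixed set suffices if the action is semifree (Tolman and Weitsman [TW00]).

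Tolman [To17] found the first non-Hamiltonian action with a finite nonempty fixed set. It has $n=3$ and $32$ fixed points, a number that Jang and Tolman [JT23] lowered to $10$. Products with projective spaces then give $10(n-2)$ fixed points in dimension $2n$, the smallest count that we have found in the literature. A Hamiltonian action has at least $n+1$ fixed points, by Morse theory. Pelayo and Tolman [PT11] proved the same bound without a momentum map, provided that the sum of the weights at some fixed point differs from the sums at all the others.

This paper proves that **for every odd $n\ge5$ there are non-Hamiltonian actions with exactly $n+1$ fixed points**, and with pairwise distinct weight sums (Theorem 5.1). Thus having as few fixed points as $\mathbb{CP}^n$ does not produce a momentum map. We do not determine the least number of fixed points without the hypothesis on the weight sums, and for even $n$ our count is $2n$.

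Section 2 builds fixed point free actions on mapping tori. The method goes back to McDuff [McD88], and Kotschick [Ko06] applied it to diffeomorphisms of a K3 surface. In Section 3 we obtain higher dimensional input from the compactified Jacobian of a linear system on a K3 surface. In Section 4 a branched covering gives invariant Lagrangian spheres with arbitrary weights. In Section 5 a symplectic cut along one such sphere creates all the fixed points.

# 2 Canonical circle actions on mapping tori

Let $P$ be a closed connected manifold of dimension $2m+1$ with a locally free circle action, generated by $\xi$. We identify forms on the orbifold $Y=P/S^1$ with basic forms on $P$. Up to normalization, the Euler class in $H^2(Y;\mathbb R)$ is $[\mathbf d\alpha_0]$, where $\alpha_0$ is any invariant one-form with $\alpha_0(\xi)=1$.

**Proposition 2.1 (The mapping torus)** *Let $\varphi$ be an equivariant diffeomorphism of $P$ and $\omega$ a closed two-form on $Y$. Suppose that $(1-t)\omega+t\varphi^*\omega$ is symplectic for all $t\in[0,1]$, and that $[\varphi^*\omega-\omega]=c[\mathbf d\alpha_0]$ with $c\ne0$. Then the mapping torus of $\varphi$ has an invariant symplectic form whose restriction to $P\times\{0\}$ is $\omega$.*

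**Proof.** Write $\varphi^*\omega-\omega=\mathbf d\alpha$, with $\alpha$ invariant and $\alpha(\xi)=c$. The form $\beta=\varphi^*\alpha-\alpha$ is basic. Choose a function $f$ on $[0,1]$ that vanishes near $0$, equals $t-1$ near $1$, and is uniformly small. On $P\times[0,1]$ set
$$\Omega=\omega+\mathbf d\big(t\alpha+f(t)\beta\big).$$
Its top power
$$\Omega^{m+1}=(m+1)\,\mathbf dt\wedge\alpha\wedge(\omega+t\,\mathbf d\alpha+f\,\mathbf d\beta)^m$$
vanishes nowhere. Near $t=1$, the form $\Omega$ is the pull back of $\omega+\mathbf d(t\alpha)$ by $(p,t)\mapsto(\varphi(p),t-1)$. Hence it descends to the mapping torus. ∎

A two-form $\eta$ on a complex orbifold is called ***positive*** on a set of tangent vectors if $\eta(v,Jv)>0$ for all nonzero $v$ in that set. It ***tames*** $J$ if it is positive on all tangent vectors. Taming forms are nondegenerate and form a convex set. We use the following version of an argument of Thurston [Th76].

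**Lemma 2.2** *Let $q$ be a holomorphic map from a compact complex orbifold to a Kähler manifold $(B,\omega_B)$. If $\eta$ is positive on $\ker Tq$, then $\eta+R\,q^*\omega_B$ tames $J$ for all large $R$.*

**Proof.** The unit vectors with $\eta(v,Jv)\le0$ form a compact set disjoint from $\ker Tq$. On that set $q^*\omega_B(v,Jv)$ has a positive lower bound, and it is nonnegative everywhere. ∎

# 3 A compactified Jacobian and a smooth translation

Fix $k\ge3$ and put $g=k-1$. Let $\mathbb C^*$ act on $\mathbb C^k\times\mathbb C^k$ by $\lambda\cdot(x,y)=(\lambda x,\lambda^{-1}y)$. We need two known facts.

**(i) The compactified Jacobian** [Mu84, Be91, OG97, Yo01]. Let $S$ be a projective K3 surface with $\operatorname{Pic}S=\mathbb ZH$, where $H$ is ample and $H^2=2g-2$. Let $\mathcal C\to B=|H|\cong\mathbb{CP}^g$ be the universal curve; all its fibers are integral. The rank one torsion free sheaves with $\chi=0$ on these curves form a connected projective manifold $X$ of complex dimension $2g$, with a holomorphic support map $\pi:X\to B$. The line bundles form an open subset whose complement has complex codimension at least two.

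For a class $w$ in the topological $K$-group of $S$ with $c_1(w)\cdot H=0$, the determinant of the cohomology of the sheaves twisted by $w$ defines a class $\theta(w)\in H^2(X;\mathbb Z)$. The map $\theta$ is an isomorphism of Hodge structures from this lattice onto $H^2(X;\mathbb Z)$.

One evaluates $\theta(w)$ on a closed oriented surface $Z\to X$ as follows. Move $Z$ into the locus of line bundles. Since $H^3(Z;\mathbb Z)=0$, there is a tautological line bundle $\mathcal U$ on $\mathcal C_Z=\mathcal C\times_BZ$. The Grothendieck–Riemann–Roch formula reads
$$\langle\theta(w),[Z]\rangle=\int_{\mathcal C_Z}\operatorname{ch}(\mathcal U)\operatorname{ch}(w)\operatorname{td}(\mathcal C/B).\tag{3.1}$$

**(ii) The local model at a reducible curve.** Let $\mathcal C\to\mathcal B$ be a polarized algebraic family of curves over a smooth base of dimension $k$. Suppose that the fiber $C$ over $b_0$ is the union of two smooth rational curves $C_1,C_2$ meeting transversally in $k$ points. Suppose also that the smoothing parameters $z_1,\dots,z_k$ of the nodes are coordinates at $b_0$.

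Let $\mathcal X$ be the relative moduli space of semistable sheaves of rank one with $\chi=0$; it is projective over $\mathcal B$ [Si94]. Put $F=F_1\oplus F_2$, where $F_i=\mathcal O_{C_i}(-1)$. Then a neighborhood of $[F]$ in $\mathcal X$ is the categorical quotient of
$$\mathcal V=\{(x,y)\in\mathbb C^{2k}\mid |x|\,|y|<r\}$$
by $\mathbb C^*$, and the support map is $z_i=x_iy_i$.

The space $\mathcal V$ carries an equivariant family of sheaves, and its orbits correspond to their isomorphism classes. The sheaf at the origin is $F$, on which $\mathbb C^*$ acts by rescaling one summand. The sheaf at $(x,y)$ is a line bundle exactly when no pair $(x_i,y_i)$ vanishes. This is the deformation theory of Casalaina-Martin, Kass and Viviani [CKV15], combined with Luna's slice theorem [Lu73].

We can now construct the space from which our examples are made. For a space over $B$, a superscript $\circ$ denotes the part over the complement of the hypersurface $\Delta$ below.

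**Proposition 3.1 (The basic data)** *There exist a connected projective manifold $X$ of complex dimension $2k-2$, a surjective holomorphic map $\pi:X\to B=\mathbb{CP}^{k-1}$, a hypersurface $\Delta\subset B$, Kähler forms $\omega_X$ and $\omega_B$, a diffeomorphism $\phi$ of $X$, and a smooth principal $\mathbb C^*$-bundle $E\to X$ with Chern class $\varepsilon$, that have the following properties.*

**(a)** *Locally on $B$ one has $\phi(x)=\Psi(x,\rho(\pi(x)))$. Here $\Psi(\cdot,\rho)$ is a holomorphic family of automorphisms that preserve $\pi$, parametrized by a complex affine space, and $\rho$ is a smooth map to that space.*

**(b)** *$\phi^*\varepsilon=\varepsilon$ and $\phi^*[\omega_X]=[\omega_X]+c\,\varepsilon$ with $c\neq0$.*

**(c)** *For some $0<s<r$, the restriction of $E$ to an open set $W\subset X$ is isomorphic to*
$$V=\Big\{(x,y)\in\mathbb C^{2k}\ \Big|\ \sum x_iy_i=s,\ |x|\,|y|<r\Big\},$$
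*and the induced map $V/\mathbb C^*\to W$ is biholomorphic. The subset $V^\circ$ is defined by $\prod x_iy_i\ne0$. The pull backs of $\omega_X$ and $\omega_B$ to the sphere $\{y=\bar x\}\subset V$ vanish.*

**(d)** *The winding numbers of the $2k$ coordinates identify $\Lambda=\pi_1(V^\circ)$ with $\mathbb Z^{2k}$. For every $N\ge1$, the group $\pi_1(E^\circ)$ has a normal subgroup of finite index whose preimage in $\Lambda$ lies in $N\Lambda$.*

**Proof.** We proceed in five steps.

**The K3 surfaces.** Let $A_1\to A_2$ be a cyclic isogeny of degree $2k+1$ between elliptic curves without complex multiplication. Its graph meets $A_1\times\{0\}$ transversally in $2k+1$ points, among which only the origin is two-torsion. On the Kummer surface of $A_1\times A_2$, these two curves give smooth rational curves $C_1,C_2$ that meet transversally in $k$ points.

Let $R_i$ be the exceptional curve over a nonzero two-torsion point of the $i$-th curve, so that $R_i\cdot C_j=\delta_{ij}$. The transcendental lattice of the Kummer surface is $U(2)\oplus\langle4(2k+1)\rangle$ (see [Mo84]), so it contains a class $\tau$ with $\tau^2=4$. The classes $e=R_1-R_2+\tau$ and $H=C_1+C_2$ satisfy
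$$e^2=0,\qquad e\cdot C_1=1,\qquad e\cdot C_2=-1,\qquad H^2=2g-2.\tag{3.2}$$

The lattice $\mathbb ZC_1\oplus\mathbb ZC_2$ is primitive, because the $R_i$ are dual to its basis. It is therefore the Picard group of a very general small deformation $S_0$ that keeps both classes algebraic. The two curves persist on $S_0$ and remain transverse. There $H$ is ample: we have $H\cdot C_i=k-2>0$, and no curve is orthogonal to both $C_1$ and $C_2$.

Choose a family of $H$-polarized K3 surfaces $S_s$ over a smooth algebraic curve through $S_0$, with local coordinate $s$. We take it transverse to the locus where $C_1$ stays algebraic, and such that $\operatorname{Pic}S_s=\mathbb ZH$ outside a countable set. Transport $e$ to the fibers with $s$ small. Let $\mathcal B$ be the union of the linear systems $|H|$ of the fibers. It is smooth of dimension $k$. Let $b_0\in\mathcal B$ be the curve $C=C_1\cup C_2$.

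We check the hypothesis of (ii). The tangent space to $\{s=0\}$ at $b_0$ is $H^0(C,K_C)$, where $K_C$ is the dualizing sheaf. On this space the $\mathbf dz_i$ are nonzero multiples of the residues at the nodes. These residues determine the section, and the only relation among them is that their sum is zero. Next, a tangent vector killed by all the $\mathbf dz_i$ preserves the nodes, and hence $C_1$, to first order. By transversality it is killed by $\mathbf ds$, so it is zero.

Thus the $z_i$ are coordinates, and $\mathbf ds=\sum c_i\,\mathbf dz_i$ at $b_0$ with every $c_i\ne0$. After multiplying the $z_i$ by units we have $s=\sum z_i$.

We take $S=S_s$ for a small real $s>0$ with $\operatorname{Pic}S_s=\mathbb ZH$. Let $\pi:X\to B$ be as in (i), and let $\Delta$ be the set of singular curves. By (ii), $X$ contains $W=V/\mathbb C^*$ as an open set, and $V^\circ$ is as stated.

**The Kähler forms.** Start with the Kähler form of a projective embedding of $\mathcal X$. Near $[F]$, the space $\mathcal X$ is the cone of matrices $\zeta=(x_iy_j)$, and the form has a potential $h$. Replace $h$ by a regularized maximum of
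$$h+\delta\,\chi\log|\zeta|\qquad\text{and}\qquad|\zeta|^2-C',$$
where $\chi$ is a cutoff equal to $1$ near $[F]$, the constant $\delta>0$ is small, and $C'$ is large. The resulting Kähler form has the same class, and has potential $|\zeta|^2$ near $[F]$. In the same way we obtain a Kähler form on $\mathcal B$ with potential $|z|^2$ near $b_0$.

These choices are made before $s$ is fixed. Let $\omega_X$ and $\omega_B$ be the restrictions to $X$ and $B$. For small $s$, the sphere $\{y=\bar x\}$ maps into the neighborhoods where the potentials are standard. On that sphere $\zeta$ is Hermitian and $z$ is real, so both forms pull back to zero.

**The translation.** Represent $e$ by an integral Čech two-cocycle on a Stein cover of $S$, and pull it back to $\mathcal C$. Cover $B$ by finitely many Stein open sets $O_j$. Since the fibers are curves, $H^2(\mathcal C|_{O_j},\mathcal O)=0$. So over $O_j$ the cocycle is the coboundary of a holomorphic one-cochain $h^j$.

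Let $\rho=(\rho_j)$ be a smooth partition of unity subordinate to the $O_j$. The functions
$$\exp\Big(2\pi i\sum_j\rho_jh^j\Big)\tag{3.3}$$
are the transition functions of a smooth line bundle on $\mathcal C$ with Chern class $e$. It is holomorphic on each fiber, of degree $e\cdot H=0$. We define $\phi$ to be tensor product with this bundle. Regarding the $\rho_j$ in (3.3) as complex parameters with sum $1$ gives (a). The inverse of $\phi$ is obtained from the dual bundle.

**The cohomology classes.** Let $L$ be the smooth line bundle on $S$ with $c_1(L)=e$. By (3.1),
$$\phi^*\theta(w)=\theta(w\otimes L).$$
Define $\varepsilon=\theta(L-1)$, and let $E$ be the corresponding bundle. Since $e^2=0$ we have $(L-1)^2=0$, and so $\phi^*\varepsilon=\varepsilon$.

The class $[\omega_X]$ is algebraic and $\operatorname{Pic}S=\mathbb ZH$. Hence $[\omega_X]=c\,\theta(1)+c'\theta(\mathrm{pt})$, where $\mathrm{pt}$ is the class of a point. The second summand is pulled back from $B$, so $c\neq0$. This proves (b).

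To compute $\varepsilon|_W$ we use the equivariant family of sheaves on $\mathcal V$. The determinant of its cohomology, twisted by $L-1$, is an equivariant line bundle on $\mathcal V$. Since $\mathcal V$ contracts equivariantly to the origin, this bundle is determined by its weight there. That weight is $\chi(F_i\otimes(L-1))=e\cdot C_i=\pm1$, where $F_i$ is the summand that is rescaled. Thus $E|_W\cong V$, after exchanging $x$ and $y$ if necessary. This completes the proof of (c).

**The fundamental groups.** The map $z_i=x_iy_i$ sends $V^\circ$ onto
$$\Big\{z\in(\mathbb C^*)^k\ \Big|\ \sum z_i=s,\ \sum|z_i|<r\Big\}.$$
In the coordinates $\arg x_i$ and $\log|x_i|$, each fiber is $\mathbb T^k$ times a convex open set. For small $s/r$, the image is homotopy equivalent to the complement of $k$ hyperplanes in general position in $\mathbb C^{k-1}$. As $k\ge3$, its fundamental group is $\mathbb Z^k$ [Ha75]. This gives $\Lambda=\mathbb Z^{2k}$.

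On each smooth fiber of $\pi$ the map $\phi$ is a translation, so $\varepsilon$ vanishes there by (b). The fiber of $E^\circ\to B^\circ$ therefore has fundamental group $A\cong\mathbb Z^{2g+1}$.

The theta characteristics form a subset $\Theta\subset X^\circ$ that is a finite covering of $B^\circ$. For a surface $Z\to\Theta$, formula (3.1) gives
$$\langle\varepsilon,[Z]\rangle=\int_{\mathcal C_Z}e\cdot\Big(c_1(\mathcal U)-\tfrac12c_1(K_{\mathcal C/B})\Big)=0,$$
because the second factor is pulled back from $Z$ and $e$ has degree zero on the fibers. So $\varepsilon|_\Theta$ is torsion, and it vanishes on a further finite covering.

It follows that $E^\circ\to B^\circ$ has a section over a connected finite covering $B_1\to B^\circ$. Hence $\pi_1(E^\circ)$ has the finite index subgroup $\Gamma_1=A\rtimes\pi_1(B_1)$, with a representation
$$\varrho:\Gamma_1\longrightarrow A\rtimes\mathrm{GL}(A)\subset\mathrm{GL}_{2g+2}(\mathbb Z).$$
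Let $\Lambda_1\subset\Lambda$ be the preimage of $\Gamma_1$. We claim that $\varrho$ is unipotent and injective on $\Lambda_1$.

Consider a loop along which $z_i$ winds $m_i$ times. By the Picard–Lefschetz formula it acts on the first homology of a smooth curve $C_b$ by $1\pm\sum m_i\langle\cdot,\delta_i\rangle\delta_i$, where the $\delta_i$ are the vanishing cycles. It also fixes the class of the fiber of $E\to X$. Since the $\delta_i$ are disjoint, unipotence follows.

With suitable orientations, the only relation among the $\delta_i$ is $\sum\delta_i=0$. For $k\ge3$ the tensors $\delta_i\otimes\delta_i$ are therefore linearly independent. So an element of the kernel has all $m_i=0$, and is represented in a torus
$$\{(t_ix_i,\ t_i^{-1}y_i)\mid t\in\mathbb T^k\}$$
lying over a single point $b\in B^\circ$.

It remains to see that $\pi_1(\mathbb T^k)$ injects into $A$. The diagonal circle is the fiber of $E\to X$ and has infinite order in $A$. The quotient $\mathbb T^k/S^1$ parametrizes line bundles on $C_b$. Letting $y$ tend to $0$ in $\mathcal V$ deforms it to a torus of line bundles on $C$. By (ii), the set $\{y=0,\ x\in(\mathbb C^*)^k\}/\mathbb C^*$ is a whole component of $\operatorname{Pic}C$, of bidegree $(-1,k-1)$ or $(k-1,-1)$. The limiting torus is a deformation retract of it. By the exponential sequence, the map $\pi_1(\mathbb T^k/S^1)\to\pi_1(\pi^{-1}(b))$ is then the specialization map $H^1(C;\mathbb Z)\to H^1(C_b;\mathbb Z)$, which is injective. The claim follows.

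Thus $\log\varrho$ embeds $\Lambda_1$ additively in the rational matrices. If $\varrho(\gamma)\equiv1$ modulo $m$, the entries of $\log\varrho(\gamma)$ lie in $\frac{m}{(2g+2)!}\mathbb Z$. For sufficiently divisible $m$ this forces $\gamma\in N\Lambda$. The kernel of $\varrho$ modulo $m$ has finite index in $\pi_1(E^\circ)$, and the intersection of its conjugates is the subgroup required in (d). ∎

# 4 Invariant Lagrangian spheres with prescribed weights

The circle acts on the sphere in Proposition 3.1 with equal weights. We change the weights by a covering branched over $\Delta$. Two more standard results are needed.

**(iii) Extension of coverings** [GR58]. A finite unramified covering of the complement of a hypersurface in a complex manifold extends uniquely to a finite branched covering by a normal complex space.

**(iv) Canonical resolution** [BM97, Wł09]. A reduced complex space has a resolution of singularities that is an isomorphism over the smooth locus and commutes with local isomorphisms and with products by manifolds. Over relatively compact open sets it is a finite sequence of blow ups along canonical centers.

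**Theorem 4.1 (Embedding of linear spheres)** *Let $k\ge3$, and let $a_1,\dots,a_k$ be positive integers with greatest common divisor $1$. There is a closed connected symplectic manifold of dimension $4k-2$, with a canonical circle action without fixed points, that contains an invariant Lagrangian submanifold equivariantly diffeomorphic to the unit sphere of $\mathbb C^k$ with weights $a_1,\dots,a_k$.*

**Proof.** We use the data of Proposition 3.1. Properties (a) and (b) pass to positive powers of $\phi$, so we may replace $\phi$ by a power when convenient. Let $N$ be the least common multiple of the $a_i$, and put $b_i=N/a_i$.

**The covering.** Consider
$$\widetilde V=\{(u,v)\in\mathbb C^{2k}\mid(u_i^{b_i},v_i^{b_i})_i\in V\},\qquad\lambda\cdot(u,v)=(\lambda^{a_i}u_i,\lambda^{-a_i}v_i)_i.\tag{4.1}$$
This is an open subset of the hypersurface $\sum(u_iv_i)^{b_i}=s$, which is smooth because $s\neq0$. The action of $\lambda$ covers that of $\lambda^N$ on $V$. Over $V^\circ$, the map $\widetilde V\to V$ is the covering associated with a subgroup $\Lambda'$ such that $N\Lambda\subset\Lambda'\subset\Lambda$.

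Take the normal subgroup given by (d) and multiply it by the image of $\Lambda'$. The result is a finite index subgroup of $\pi_1(E^\circ)$ whose preimage in $\Lambda$ is exactly $\Lambda'$. It defines a connected finite covering $E'\to E^\circ$, one of whose components over $V^\circ$ is $\widetilde V^\circ$.

The action of $\mathbb C$ on $E^\circ$ through the exponential lifts to $E'$. The element $2\pi iN$ acts as a deck transformation that is trivial on $\widetilde V^\circ$, and hence trivial everywhere. We obtain a $\mathbb C^*$-action on $E'$ that extends (4.1).

By (b), $\phi$ lifts to a bundle automorphism of $E$, which preserves $E^\circ$. A finitely generated group has finitely many subgroups of a given index, so a power of this automorphism lifts to $E'$. The lift commutes with the action.

**The compactification.** A smooth trivialization $E|_O\cong O\times\mathbb C^*$ makes $E|_O$ a complex manifold. Extend $E'$ over it by (iii), and resolve the extension by (iv). This gives a complex manifold $\widetilde E_O$, proper over $O\times\mathbb C^*$, with a holomorphic $\mathbb C^*$-action.

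Both the changes of trivialization and the lift of $\phi$ have the local form
$$(x,\lambda)\longmapsto\big(\Psi(x,\rho(\pi(x))),\ e^{f(x)}\lambda\big),\tag{4.2}$$
with $f$ smooth. For a change of trivialization, $\Psi$ is the identity.

Regard $\rho$ and $f$ as independent parameters. Then (4.2) is a holomorphic family of local biholomorphisms that preserve the preimage of $\Delta$. By homotopy lifting, the given lift of (4.2) to the covering determines a lift of this whole family. By the uniqueness in (iii) and the functoriality in (iv), the lifted family extends holomorphically to the resolutions. Substituting the smooth functions $\rho(\pi(x))$ and $f(x)$ shows that the lift of (4.2) extends smoothly. The same holds for its inverse.

All compatibility relations hold on the dense subset $E'$, hence everywhere. So the $\widetilde E_O$ glue to a connected manifold $\widetilde E$ with a proper, locally free $\mathbb C^*$-action and an equivariant diffeomorphism that covers $\phi$. Since $\widetilde V$ is smooth, it is a connected component of the part of $\widetilde E$ over $W$. Put
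$$P=\widetilde E/\mathbb R_{>0},\qquad Y=\widetilde E/\mathbb C^*=P/S^1.$$
The manifold $P$ is closed and connected. We write $\varphi$ for the induced diffeomorphisms of $P$ and $Y$.

The parameter $f$ only moves points along orbits. Therefore $Y$ is a complex orbifold, and the projection $p:Y\to X$ is holomorphic. Explicitly, $p^{-1}(O)$ is the quotient by $\mathbb Z/N$ of the preimage of $O\times\{1\}$ in $\widetilde E_O$. The class $p^*\varepsilon$ is $N$ times the Euler class of $P\to Y$.

Let $q=\pi\circ p$, so that $q\circ\varphi=q$. The parameter $\rho$ is constant to first order along $\ker Tq$. Consequently,
$$T\varphi\ \text{ preserves }\ker Tq\text{ and is complex linear on it.}\tag{4.3}$$

Finally, consider
$$\Sigma=\{v=\bar u\}=\Big\{u\ \Big|\ \sum|u_i|^{2b_i}=s\Big\}\subset\widetilde V.$$
It embeds in $P$, and radial projection identifies it equivariantly with the unit sphere with weights $a_i$.

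**The symplectic form.** We first find a closed form $\eta$ on $Y$ that is positive on $\ker Tp$, has $\varphi$-invariant class, and pulls back to zero on $\Sigma$.

The gluing maps preserve the canonical centers, so $p$ is a finite sequence of blow ups followed by a finite map. Hence there is a divisor $G$, exceptional for the resolution, such that $\mathcal O(-G)$ is ample over $X$. Over small open subsets of $X$ this bundle has metrics of positive curvature. Patch their logarithms with a partition of unity on $X$. The derivatives of the partition do not contribute on $\ker Tp$, so the resulting curvature form $\eta_0$ is positive there.

The class of $\eta_0$ is a linear combination of the classes of the components of $q^{-1}(\Delta)$. The map $\varphi$ permutes these finitely many components. After passing to a power, it fixes $[\eta_0]$.

The set $\widetilde W=\widetilde V/\mathbb C^*$ is disjoint from $G$, so $\eta_0$ is exact on it. The map $\iota(u,v)=(\bar v,\bar u)$ induces an antiholomorphic involution of $\widetilde W$, which covers an involution of $W$ and fixes the image of $\Sigma$ pointwise. On $\widetilde W$ we can thus write
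$$\tfrac12(\eta_0-\iota^*\eta_0)=\eta_0+\mathbf d\beta.$$
This form is positive on $\ker Tp$ and vanishes on $\Sigma$. Choose a function $\chi:W\to[0,1]$ with compact support that equals $1$ near the image of $\Sigma$. Set
$$\eta=\eta_0+\mathbf d\big((\chi\circ p)\beta\big),$$
with the second term extended by zero outside $\widetilde W$. On $\ker Tp$ this is a convex combination of two positive forms. So $\eta$ has the three properties we wanted.

By Lemma 2.2 applied to $p$, the form $\omega'=\eta+R\,p^*\omega_X$ tames $J$ for large $R$. By (4.3), $\varphi^*\omega'$ is positive on $\ker Tq$. Lemma 2.2 applied to $q$ now shows that, for large $R'$, both
$$\omega=\omega'+R'q^*\omega_B\qquad\text{and}\qquad\varphi^*\omega=\varphi^*\omega'+R'q^*\omega_B$$
tame $J$. The segment between them therefore consists of symplectic forms. Moreover, by (b),
$$[\varphi^*\omega-\omega]=R\,c\,p^*\varepsilon$$
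is the Euler class multiplied by a nonzero constant.

Proposition 2.1 gives an invariant symplectic form on the mapping torus of $\varphi$. This manifold is closed and connected, has dimension $4k-2$, and the circle acts on it locally freely. By (c) and the choice of $\eta$, the form vanishes on $\Sigma\times\{0\}$, which has dimension $2k-1$. ∎

# 5 Non-Hamiltonian actions with $n+1$ fixed points

**Theorem 5.1 (Non-Hamiltonian actions with $n+1$ fixed points)** *Let $n=2k-1\ge5$, and let $a_1,\dots,a_k$ be distinct positive integers with greatest common divisor $1$. There is a closed connected symplectic manifold of dimension $2n$ with an effective, canonical, non-Hamiltonian circle action that has exactly $n+1$ fixed points $p_1^\pm,\dots,p_k^\pm$. The weights at $p_i^+$ are*
$$a_i,\qquad a_j-a_i,\quad-a_j-a_i\qquad(j\ne i),\tag{5.1}$$
*and the weights at $p_i^-$ are their negatives.*

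**Proof.** Let $M_0\supset\Sigma$ be given by Theorem 4.1. By the equivariant Lagrangian neighborhood theorem [We71], an invariant neighborhood of $\Sigma$ is symplectomorphic to a neighborhood of the zero section in $T^*S^n$, with the cotangent lift of the linear action. Away from the zero section, the length of covectors in the round metric generates the normalized geodesic flow. This is a free circle action that commutes with the given one.

Remove a small open disk bundle from $M_0$, and collapse the orbits of the geodesic flow on the boundary. This symplectic cut [Le95] is a closed connected symplectic manifold $M$ with a canonical circle action. It is the union of an invariant open subset of $M_0$, which has no fixed points, and the space $Q$ of oriented great circles of $S^n$.

The fixed points in $Q$ are the invariant oriented real two-planes of $\mathbb C^k$. Since the $a_i$ are positive and distinct, these are the $k$ coordinate lines, each with its two orientations. There are thus $2k=n+1$ fixed points.

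To find the weights, consider the other half of the cut, the compactified disk bundle. It is the quadric
$$\Big\{\sum x_iy_i=x_0^2\Big\}\subset\mathbb{CP}^{2k},$$
where $x_i$, $y_i$, and $x_0$ have weights $a_i$, $-a_i$, and $0$, and $Q$ is the section $x_0=0$. At the point where only $x_i$ is nonzero, the weights tangent to $Q$ are $\pm a_j-a_i$ for $j\ne i$, and the normal weight is $-a_i$. The normal bundle of $Q$ in $M$ is dual to its normal bundle in the quadric. This gives (5.1), and the point where only $y_i$ is nonzero gives the opposite weights.

The numbers in (5.1) have greatest common divisor $1$, so the action is effective. Every fixed point has weights of both signs. A momentum map on the closed manifold $M$ would have a minimum, which would be a fixed point with all weights of one sign. Hence there is no momentum map. ∎

**Corollary 5.2** *Let $n\geq5$ be odd. Consider the non-Hamiltonian canonical circle actions on closed connected $2n$-manifolds that have isolated fixed points, one of which has a weight sum different from those of all the others. The least number of fixed points of such an action is exactly $n+1$.*

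**Proof.** The lower bound is the theorem of Pelayo and Tolman [PT11] quoted in the introduction. In Theorem 5.1 the weight sum at $p_i^\pm$ is $\mp(n-2)a_i$, and these $n+1$ numbers are distinct. ∎

**Remark 5.3** For even $n\ge6$, the product of $S^2$ with an example of dimension $2n-2$ carries a non-Hamiltonian action with $2n$ fixed points. We do not know whether $n+1$ can be reached for all large even $n$. The construction above does not apply there, since every circle action on an even dimensional sphere has fixed points. ♦
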